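\documentclass[letterpaper,11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,cite}
\allowdisplaybreaks[4]
\newtheorem{theorem}{Theorem}
\newcommand{\inprod}[2]{\langle#1, #2\rangle}
\newcommand{\ones}{\mathbf 1}
\newcommand{\cK}{\mathcal K}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\GM}{\mathrm{GM}}
\newcommand{\AM}{\mathrm{AM}}
\newcommand{\argmax}{\mathop{\rm argmax}}

\title{Width-independent Bregman methods\\ for multistage linear programs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give two Bregman primal--dual methods for staircase linear programs,
in which constraints $P_sx_s\le C_sx_{s+1}$ with arbitrary nonnegative
matrices link $m$ stages.
For every fixed $m$, relative accuracy $\epsilon$ is reached with
$\mathrm{polylog}(n/\epsilon)/\epsilon$ matrix--vector products,
where $n$ is the largest block dimension.
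No matrix norm, distance to the solution, or condition number enters the
bound. This extends width-independent optimization from packing and
covering problems to any fixed number of stages.
It follows that zero-sum extensive-form games of bounded depth can be
solved at an $O(1/k)$ rate with a constant that is polylogarithmic in the
size of the game. It also follows that refereed games with any constant
number of rounds characterize PSPACE.
\end{abstract}

\section{Introduction}

We study first-order methods for the staircase linear program
\begin{equation}\label{e-prob}
\begin{array}{ll}
\mbox{maximize} & c^Tx_1\\
\mbox{subject to} & P_sx_s\le C_sx_{s+1},\quad s=1,\ldots,m-1\\
& P_mx_m\le b,\qquad x_1,\ldots,x_m\ge0,
\end{array}
\end{equation}
where $P_s$, $C_s$, $b$, $c$ are nonnegative.
This is the standard model of production in $m$ stages: activities $x_s$
consume the goods $P_sx_s$ and deliver the goods $C_{s-1}x_s$ to the next
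stage. It also contains all two-person zero-sum games with perfect recall.

Problem~\eqref{e-prob} is an instance of minimizing $f(x)+g(Ax)+h(x)$.
Jiang and Vandenberghe~\cite{JV} analyze Bregman splitting methods for
that class, extending \cite{Con,Vu,ChP}, and prove $O(1/k)$ ergodic rates.
One of their two reasons for using Bregman distances is preconditioning.
Their bounds, however, still involve a norm of $A$ and the distances from
the starting point to the primal and dual solutions. Relative to the
optimal value, the product of these quantities depends on the scaling of
the data and can grow polynomially with the dimension.
It is natural to ask for which problems a good kernel removes this
dependence. A method is called \emph{width-independent} if the number of
iterations needed for relative accuracy $\epsilon$ is polynomial in
$1/\epsilon$ and the logarithm of the dimension.

Such methods are known for \emph{positive} linear programs, in which no
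constraint has coefficients of both signs. For packing and covering
problems ($m=1$), Luby and Nisan~\cite{LN} obtained
$\tilde O(\epsilon^{-4})$ iterations. After the improvements
in~\cite{AO,MRWZ}, Diakonikolas and Kornowski~\cite{DK} recently reached
$\tilde O(\epsilon^{-1})$. Mixed packing--covering problems ($m=2$ with
scalar $x_1$) are treated in~\cite{You01,MRWZ}, and the facility location
relaxation, by a separate argument, in~\cite{You14}.
A constraint $Px\le Cx'$ can be made positive by complementing $x'$, but
errors are then measured against the largest possible value of $Cx'$,
which may far exceed its value at the solution. The difficulty
in~\eqref{e-prob} is that the scales of the variables and of the
constraints are unknown at every stage. To our knowledge no
width-independent method was known for the general problem with $m\ge2$.

We show that every fixed number of stages can be handled.
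Let $n$ be the largest dimension of a block. The results are the following.
\begin{itemize}
\item A nested multiplicative algorithm, with no stepsizes, solves
\eqref{e-prob} to relative accuracy $\epsilon$ in
$\lceil 2m\log n/\epsilon\rceil^{2m}$ iterations (Theorem~\ref{t-nested}).
It rests on multiplicative counterparts of the Moreau decomposition and of
the composition rule, the two Euclidean tools whose absence is pointed out
in~\cite{JV}.

\item The main result is a Bregman primal--dual method that needs
\[
(m\log(n/\epsilon))^{O(m^2)}\big/\epsilon
\]
matrix--vector products (Theorem~\ref{t-main}). Thus the
$\tilde O(1/\epsilon)$ bound of~\cite{DK} for one stage holds for every
fixed number of stages, with a larger power of the logarithm.

\item For extensive-form games of bounded depth, the number of iterations
is polylogarithmic in the size of the game (Theorem~\ref{t-games}).
The bounds for dilated entropy kernels~\cite{HGPS,KWKS} and for
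counterfactual regret minimization~\cite{ZJBP} are polynomial in the size.

\item Refereed games with a constant number of rounds characterize PSPACE
(Theorem~\ref{t-rg}). Feige and Kilian~\cite{FK} proved this for one round
and showed that polynomially many rounds give EXP. Gutoski and
Wu~\cite{GW} extended the PSPACE bound to games in which the referee
finishes with one player before turning to the other. As far as we know,
the constant-round case had remained open.
\end{itemize}

Several ingredients come from earlier work. The multiplicative
decomposition is Lozanovskii's factorization~\cite{Loz}; see
also~\cite{CKLMS}. One level of the nested algorithm is the
expectation--maximization iteration, and its entropy analysis goes back
to~\cite{Ari,CT}. Kernels that couple primal and dual variables appear
in~\cite{HeY,JV}. Weighting the entropy of one variable by a linear
function of another is Sherman's idea~\cite{She}, developed
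in~\cite{BSW,JT}. The new steps are an averaging rule under which errors
add from level to level, and a kernel with a hierarchy of weights,
analyzed through one-sided estimates between iterates.

Section~\ref{s-duality} introduces the dual problem and a merit function,
and Section~\ref{s-bregman} the Bregman distances. The two algorithms are
analyzed in Sections~\ref{s-nested} and~\ref{s-main}.
Section~\ref{s-games} treats games.

\section{Duality theory and merit function}\label{s-duality}

Inequalities, quotients and scalar functions of vectors are componentwise,
and $x\circ y$ is the componentwise product. We write $x_+=\max\{x,0\}$
and $x_-=\max\{-x,0\}$.

\subsection{Problem formulation}

We assume that $b,c>0$ and that no $P_s$ or $C_s$ has a zero row or column.
This can be arranged in two sweeps. The first, from stage $m$ to stage~1,
removes variables that are forced to zero and variables that consume
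nothing, together with the constraints that these settle. The second, from
stage~1 to stage $m$, removes variables that deliver nothing and
constraints with zero left-hand side.

In Section~\ref{s-nested} we allow a more general last constraint,
\begin{equation}\label{e-last}
P_mx_m\le v,\qquad v\in\cK,
\end{equation}
where $\cK$ is a compact convex set of nonnegative vectors that contains a
positive vector. Its support function is denoted by $\sigma_\cK$.
Problem~\eqref{e-prob} is the case $\cK=\{b\}$.

\subsection{Dual problem}

The dual problem is
\begin{equation}\label{e-dual}
\begin{array}{ll}
\mbox{minimize} & \sigma_\cK(y_m)\\
\mbox{subject to} & c\le P_1^Ty_1,\qquad y_1,\ldots,y_m\ge0\\
& C_s^Ty_s\le P_{s+1}^Ty_{s+1},\quad s=1,\ldots,m-1.
\end{array}
\end{equation}
We interleave the two problems. Let $q=2m$, let $z_0$ be a scalar, and put
\[
z_{2s-1}=x_s,\quad z_{2s}=y_s,\qquad
A_1=c,\quad A_{2s}=P_s,\quad A_{2s+1}=C_s^T.
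\]
We call $t$ the \emph{level} of $z_t$. The dimension of $z_t$ is $n_t$, and
$n=\max\{2,n_1,\ldots,n_q\}$. Define
\[
w_t=A_tz_{t-1}\quad(1\le t\le q),\qquad
v_t=A_{t+1}^Tz_{t+1}\quad(0\le t<q),\qquad v_q\in\cK.
\]
With $z_0=1$, the constraints of the two problems are $w_t\le v_t$ for
$t=1,\ldots,q$. Even $t$ gives the primal constraints and odd $t$ the dual
constraints. The primal objective is $v_0$. Weak duality follows from
\[
z_0v_0=\inprod{z_1}{w_1}\le\inprod{z_1}{v_1}=\inprod{z_2}{w_2}\le\cdots
\le\inprod{z_q}{v_q}\le\sigma_\cK(z_q).
\]

\subsection{Merit function}

For positive $z=(z_0,\ldots,z_q)$ and positive $v_q\in\cK$, define
\begin{equation}\label{e-merit}
\eta(z)=\log\frac{\sigma_\cK(z_q)}{z_0v_0}+\sum_{t=1}^q\log\gamma_t,
\qquad \gamma_t=\max_j\frac{(w_t)_j}{(v_t)_j}.
\end{equation}
Since $q$ is even, there are unique scalars $\beta_t$ with
$\beta_0=1/z_0$, $\beta_{q+1}=1$, and $\beta_{t+1}=\gamma_t\beta_{t-1}$
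for $t=1,\ldots,q$. The vectors $\beta_tz_t$ are exactly primal and dual
feasible. Because $\prod_t\gamma_t=\beta_q/(\beta_0\beta_1)$, the ratio of
their objective values is
$\beta_q\sigma_\cK(z_q)/(\beta_1v_0)=e^{\eta(z)}$.
We therefore say that $z$ solves the problem to \emph{relative accuracy}
$\epsilon$ if $\eta(z)\le\epsilon$.

\section{Bregman distances}\label{s-bregman}

We use the relative entropy, and the distance generated by the weighted
logarithmic barrier $-\sum_j\pi_j\log z_j$ with $\pi>0$:
\[
\KL(\rho,\rho')=\sum_j\Big(\rho_j\log\frac{\rho_j}{\rho_j'}-\rho_j+\rho_j'\Big),
\qquad d_\pi(z,z')=\sum_j\pi_jH(z_j/z_j'),
\]
where $H(\tau)=\tau-1-\log\tau$.

The barrier admits a multiplicative Moreau decomposition. Let
\begin{equation}\label{e-moreau}
v=\argmax_{v'\in\cK}\sum_j\pi_j\log v_j',\qquad z=\pi/v.
\end{equation}
The optimality condition for $v$ is $\sigma_\cK(z)=\inprod zv=\ones^T\pi$.
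It says that $v\in\partial\sigma_\cK(z)$, so $z$ minimizes
$\sigma_\cK(z)-\sum_j\pi_j\log z_j$. The same kernel, added to the
indicator of $\cK$ and to its conjugate, thus produces the two factors of
$\pi=z\circ v$.

The two distances are related as follows. If $\rho=z\circ p$ and
$\rho^\star=z^\star\circ p^\star$, with all vectors positive, then
\begin{equation}\label{e-two}
d_{\rho^\star}(z,z^\star)+\inprod{p-p^\star}{z-z^\star}\le\KL(\rho^\star,\rho).
\end{equation}
Indeed, expanding both sides shows that their difference is
$d_{\rho^\star}(p,p^\star)\ge0$.

\section{Nested multiplicative algorithm}\label{s-nested}

The first algorithm carries the decomposition~\eqref{e-moreau} through the
matrices $A_q,\ldots,A_1$, one at a time.

\subsection{Algorithm}

Fix an integer $J\ge1$. For $t=0,\ldots,q$ we define a procedure
$\mathcal N_t$. It takes a positive $n_t$-vector $\pi$ and returns positive
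vectors $(z_t,\ldots,z_q,v_q)$. The procedure $\mathcal N_q$
is~\eqref{e-moreau}. To evaluate $\mathcal N_{t-1}(\pi)$, set
$\rho^{(1)}=(\ones^T\pi/n_t)\ones$ and compute, for $i=1,\ldots,J$,
\begin{subequations}\label{e-nested}
\begin{align}
(z_t^{(i)},\ldots,z_q^{(i)},v_q^{(i)})&=\mathcal N_t(\rho^{(i)})\\
z_{t-1}^{(i)}&=\pi/(A_t^Tz_t^{(i)})\\
\rho^{(i+1)}&=z_t^{(i)}\circ(A_tz_{t-1}^{(i)}).
\end{align}
\end{subequations}
Return the \emph{geometric} mean of the vectors $z_{t-1}^{(i)}$ and the
\emph{arithmetic} means of all the other blocks.

\begin{theorem}\label{t-nested}
The output of $\mathcal N_0(1)$ satisfies $\eta(z)\le q\log n/J$.
It is computed with $J^q$ evaluations of~\eqref{e-moreau} and $J^t$
products with each of $A_t$ and $A_t^T$. In particular,
$J=\lceil2m\log n/\epsilon\rceil$ gives relative accuracy $\epsilon$.
\end{theorem}

\subsection{Convergence analysis}

We show that the output of $\mathcal N_t(\pi)$ satisfies
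\begin{equation}\label{e-inv}
z_t\circ v_t\ge\pi,\qquad v_q\in\cK,\qquad\sigma_\cK(z_q)\le\ones^T\pi,
\qquad w_s\le n^{1/J}v_s\quad(t<s\le q).
\end{equation}
Theorem~\ref{t-nested} follows by substituting the case $t=0$, $\pi=1$
in~\eqref{e-merit}.

\begin{proof}
For $t=q$ this was shown in Section~\ref{s-bregman}. Assume it for $t$ and
consider~\eqref{e-nested}. Every $\rho^{(i)}$ has sum $\ones^T\pi$, since
$\ones^T\rho^{(i+1)}=\inprod{z_{t-1}^{(i)}}{A_t^Tz_t^{(i)}}$.
The last three conditions in~\eqref{e-inv} are convex constraints on
$(z_t,\ldots,z_q,v_q)$. They hold for each $i$, and hence for the
arithmetic means.

Write $\GM$ and $\AM$ for the two means over $i$. The first condition at
level $t-1$ holds because
\[
z_{t-1}\circ v_{t-1}=\GM(\pi/v_{t-1}^{(i)})\circ\AM(v_{t-1}^{(i)})\ge\pi.
\]
It remains to bound $w_t$. The hypothesis
$z_t^{(i)}\circ v_t^{(i)}\ge\rho^{(i)}$ gives
\[
A_tz_{t-1}^{(i)}=\rho^{(i+1)}/z_t^{(i)}\le v_t^{(i)}\circ\rho^{(i+1)}/\rho^{(i)}.
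\]
By H\"older's inequality and the nonnegativity of $A_t$,
\[
w_t=A_t\,\GM(z_{t-1}^{(i)})\le\GM(A_tz_{t-1}^{(i)})
\le\GM(v_t^{(i)})\circ\big(\rho^{(J+1)}/\rho^{(1)}\big)^{1/J}
\le n^{1/J}\AM(v_t^{(i)}).
\]
The last step uses $\rho^{(J+1)}\le(\ones^T\pi)\ones=n_t\rho^{(1)}$.
\end{proof}

\section{Bregman primal--dual algorithm with a coupled kernel}\label{s-main}

In Theorem~\ref{t-nested} each level costs a factor $1/\epsilon$. We now
place the nested loops inside a proximal point iteration. They then
converge linearly, and only the outer loop has length $1/\epsilon$.

\begin{theorem}\label{t-main}
For $0<\epsilon\le1/2$, the deterministic algorithm of this section
solves~\eqref{e-prob} and its dual to relative accuracy $\epsilon$ with
$(m\log(n/\epsilon))^{O(m^2)}/\epsilon$ componentwise vector operations
and products with the matrices $P_s$, $C_s$ and their transposes.
\end{theorem}

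\paragraph{Assumptions}
Throughout the section $\cK=\{b\}$, $A_{q+1}=b^T$ and $z_{q+1}=1$.
A change of variables $z_t=R_t\tilde z_t$ with positive diagonal $R_t$
(and $R_{q+1}=1$) replaces $A_t$ by $R_tA_tR_{t-1}$ and leaves $\eta$
unchanged. Choosing $R_q,\ldots,R_0$ in this order, we may assume that
\begin{equation}\label{e-stoch}
A_t^T\ones=\ones,\qquad t=1,\ldots,q+1.
\end{equation}
In particular $b=\ones$ and $A_t\ones\le n\ones$. The parameters are
\begin{equation}\label{e-param}
\delta=\frac{\epsilon}{\Gamma(2n)^{q+1}},\qquad
\Lambda=3\log\frac1\delta,\qquad
\theta_t=(\Gamma\Lambda^2)^{-t},\qquad\omega_t=2\Lambda\theta_t,
\end{equation}
where $\Gamma$ is a sufficiently large absolute constant. Note that
$\Lambda\ge q$, $qn\delta\le\epsilon/\Gamma$, and
$\sum_{t\ge1}\omega_t=O(1/\Gamma)$. Until Section~\ref{s-count}, the
constants in $O(\cdot)$ are absolute and do not depend on $\Gamma$.

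\subsection{Derivation from the Bregman proximal point method}

\subsubsection{A primal--dual kernel}

For $t=1,\ldots,q$ we define four functions of a scalar $\zeta\ge0$.
Omitting the subscript $t$, they are
\[
\alpha(\zeta)=(1-20\omega)\zeta^{1-\theta},\qquad
a(\zeta)=\zeta-\alpha(\zeta),\qquad
\chi(\zeta)=\frac{2\zeta^{1-\theta}}{1-\omega}-2\zeta,\qquad\psi=a+\chi.
\]
They satisfy
\begin{equation}\label{e-lambda}
\zeta+\psi(\zeta)=\lambda\alpha(\zeta),\qquad
\lambda=\frac2{(1-\omega)(1-20\omega)}-1.
\end{equation}
Here $\lambda_t\ge1$ and $\prod_t\lambda_t=1+O(1/\Gamma)$.

On the interval $I=[\delta^3,\delta^{-3}]=[e^{-\Lambda},e^\Lambda]$, both
$\zeta^{-\theta}$ and $(1-\theta)\zeta^{-\theta}$ lie in
$[1-\omega,1+\omega]$. Hence the derivatives on $I$, and the difference
quotients on $I\cup\{0\}$, lie in the following ranges:
\begin{equation}\label{e-slopes}
a:\ [19\omega,21\omega],\qquad\chi:\ [0,5\omega],\qquad
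\psi:\ [19\omega,26\omega].
\end{equation}
Also $-\psi''(\zeta)\ge\theta/(2\zeta)$ on $I$. For $\zeta,\zeta'\in I$
this gives
\begin{equation}\label{e-conc}
\psi'(\zeta')(\zeta-\zeta')-\psi(\zeta)+\psi(\zeta')
\ge\frac{\theta(\zeta-\zeta')^2}{4\max\{\zeta,\zeta'\}}.
\end{equation}

Put $w_0=1/z_0$. The map $M$ with blocks $M_t(z)=v_t-w_t$, $t=0,\ldots,q$,
is monotone on the positive orthant, since its linear part is
skew-symmetric. The optimality conditions are
$z\ge0$, $M(z)\ge0$, $z\circ M(z)=0$. As in~\cite{JV}, we start from the
Bregman proximal point iteration~\cite{Eck}
\[
M(z^{(k)})+\nabla\phi(z^{(k)})-\nabla\phi(z^{(k-1)})=0
\]
with a kernel that couples the primal and dual variables. We take
\[
\phi(z)=-\log z_0-\sum_{t=1}^q\inprod{A_tz_{t-1}}{\psi_t(z_t)}.
\]
Its gradient has blocks $-g_t-A_{t+1}^T\psi_{t+1}(z_{t+1})$, where
$\psi_{q+1}=0$ and
\[
g_0=1/z_0,\qquad g_t=w_t\circ\psi_t'(z_t)\quad(t\ge1).
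\]
Convexity of $\phi$ will not be needed.

We make two changes to the iteration. In the term
$A_{t+1}^T\psi_{t+1}(z_{t+1})$ we delay the part $\chi$ by one iteration,
as in reflected gradient methods~\cite{MT}. This makes the update a
convex--concave problem. We also add the gradient of
$\delta\sum_{t,j}((z_t)_j-\log(z_t)_j)$, which keeps the iterates in $I$.

\subsubsection{Algorithm}

For $k\le0$ and $t\le q$, set $z_t^{(k)}=w_t^{(k)}=g_t^{(k)}=0$.
We abbreviate $a_t^{(k)}=a_t(z_t^{(k)})$, and similarly for $\chi$ and
$\psi$. For $k\ge1$ let $u_{q+1}^{(k)}=1$ and
\begin{subequations}\label{e-alg}
\begin{align}
u_t^{(k)}&=\alpha_t(z_t^{(k)})+a_t^{(k-1)}-\chi_t^{(k-1)}+\chi_t^{(k-2)},
&&1\le t\le q,\\
p_t^{(k)}&=A_{t+1}^Tu_{t+1}^{(k)}+g_t^{(k-1)}+\delta\ones,&&0\le t\le q,\\
\rho_t^{(k)}&=z_t^{(k)}\circ(w_t^{(k)}+g_t^{(k)})+\delta\ones,&&0\le t\le q.
\end{align}
\end{subequations}
The modified iteration is the system
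$z_t^{(k)}\circ p_t^{(k)}=\rho_t^{(k)}$. We accept any $z^{(k)}>0$ with
\begin{equation}\label{e-accept}
e^{-\delta}\rho_t^{(k)}\le z_t^{(k)}\circ p_t^{(k)}\le e^\delta\rho_t^{(k)},
\qquad t=0,\ldots,q.
\end{equation}
Section~\ref{s-inner} shows how to compute such a point.
By~\eqref{e-lambda},
\begin{equation}\label{e-rho}
\rho_0=2+\delta,\qquad
\rho_t=\kappa_t\,w_t\circ\alpha_t(z_t)+\delta\ones\quad(t\ge1),\qquad
\kappa_t=\lambda_t(1-\theta_t).
\end{equation}
After $K$ iterations the algorithm returns $\hat z$, defined by
\begin{equation}\label{e-out}
\bar z_t=\frac1K\sum_{k=1}^Kz_t^{(k)},\qquad
\hat z_t=\bar z_t+\delta(2n)^t\ones,\qquad t=0,\ldots,q.
\end{equation}

\subsection{Convergence analysis}

We write $\Delta f^{(k)}=f^{(k)}-f^{(k-1)}$ for any sequence $f$. With this
notation,
\begin{equation}\label{e-u}
u_t^{(k)}=z_t^{(k)}-\Delta a_t^{(k)}-\Delta\chi_t^{(k-1)}.
\end{equation}

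\subsubsection{Bounds on the iterates}

We first show that, for $k\ge1$ and $0\le t\le q$,
\begin{equation}\label{e-bounds}
\inprod{z_t^{(k)}}{p_t^{(k)}}\le3,\qquad
\delta^3\ones\le z_t^{(k)}\le(3/\delta)\ones.
\end{equation}
The entries of the iterates therefore lie in $I$, and~\eqref{e-slopes} gives
\begin{equation}\label{e-signs}
0\le g_t^{(k)}\le w_t^{(k)},\qquad
u_t^{(k)}\ge(1-21\omega_t)z_t^{(k)}+\chi_t^{(k-1)}\quad(t\ge1).
\end{equation}

\begin{proof}
Assume~\eqref{e-bounds} for the earlier iterations. Then $g_t^{(k-1)}\ge0$
and, by~\eqref{e-slopes}, $u_t^{(k)}\ge\alpha_t(z_t^{(k)})$.
We drop the superscript $k$. We have
$\inprod{w_t}{\alpha_t(z_t)}\le\inprod{z_{t-1}}{A_t^Tu_t}
\le\inprod{z_{t-1}}{p_{t-1}}$. By \eqref{e-accept} and~\eqref{e-rho},
\[
z_0p_0\le e^\delta(2+\delta),\qquad
\inprod{z_t}{p_t}\le e^\delta\big(\lambda_t\inprod{z_{t-1}}{p_{t-1}}+n\delta\big).
\]
Hence $\inprod{z_t}{p_t}\le2+O(1/\Gamma)\le3$. The upper bound on $z_t$
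follows from $p_t\ge\delta\ones$, and it implies $u_t\le(6/\delta)\ones$.

For $t\ge1$ we have $g_t^{(k-1)}\le w_t^{(k-1)}\le(3n/\delta)\ones$.
So $p_t\le(10n/\delta)\ones$ by~\eqref{e-stoch}, and
$z_t\ge e^{-\delta}\delta/p_t\ge\delta^3\ones$.
For $t=0$ we have $p_0\le\delta^{-3}+7/\delta$, and
$z_0\ge2e^{-\delta}/p_0\ge\delta^3$.
\end{proof}

\subsubsection{One-iteration analysis}

Define $F_t^{(k)}=\inprod{A_tz_{t-1}^{(k)}}{u_t^{(k)}}$ for $1\le t\le q+1$.
These numbers are at most 3, and $F_{q+1}^{(k)}=\ones^Tz_q^{(k)}$ is the
dual objective. We show that
\begin{equation}\label{e-one0}
F_1^{(k)}\le2-z_0^{(k)}/z_0^{(k-1)}+(n+3)\delta,\qquad k\ge2,
\end{equation}
and that, for $1\le t\le q$ and $k\ge1$,
\begin{equation}\label{e-one}
F_{t+1}^{(k)}-F_t^{(k)}\le\Delta G_t^{(k)}-\ones^Td_t^{(k)}
+\inprod{\Delta w_t^{(k)}}{\Delta\psi_t^{(k)}+\Delta\chi_t^{(k-1)}}+(n+3)\delta,
\end{equation}
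where
\[
G_t^{(k)}=\inprod{z_t^{(k)}}{g_t^{(k)}}-\inprod{w_t^{(k)}}{\Delta\chi_t^{(k)}},
\qquad
d_t^{(k)}=g_t^{(k-1)}\circ\Delta z_t^{(k)}-w_t^{(k-1)}\circ\Delta\psi_t^{(k)}.
\]
Moreover $G_t^{(0)}=0$ and $G_t^{(k)}\le7$.

\begin{proof}
By \eqref{e-accept} and~\eqref{e-bounds},
$\inprod{z_t^{(k)}}{p_t^{(k)}}\le\ones^T\rho_t^{(k)}+3\delta$.
Substituting~\eqref{e-alg} gives
\[
F_{t+1}^{(k)}\le\inprod{z_t^{(k)}}{w_t^{(k)}}
+\inprod{z_t^{(k)}}{\Delta g_t^{(k)}}+(n+3)\delta.
\]
For $t=0$ this is~\eqref{e-one0}. For $t\ge1$, \eqref{e-u} shows that
$\inprod{z_t^{(k)}}{w_t^{(k)}}=F_t^{(k)}
+\inprod{w_t^{(k)}}{\Delta a_t^{(k)}+\Delta\chi_t^{(k-1)}}$.
In each coordinate,
\begin{align*}
z^{(k)}\Delta g^{(k)}&=\Delta(zg)^{(k)}-d^{(k)}-w^{(k-1)}\Delta\psi^{(k)},\\
w^{(k)}(\Delta a^{(k)}+\Delta\chi^{(k-1)})
&=w^{(k)}\Delta\psi^{(k)}-\Delta(w\,\Delta\chi)^{(k)}
+\Delta w^{(k)}\Delta\chi^{(k-1)}.
\end{align*}
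Adding these identities gives~\eqref{e-one}. Finally, by~\eqref{e-signs},
\[
G_t^{(k)}\le\ones^T\rho_t^{(k)}+\inprod{w_t^{(k)}}{\chi_t^{(k-1)}}
\le3e^\delta+F_t^{(k)}\le7.\qedhere
\]
\end{proof}

\subsubsection{One-sided variation of the iterates}

The inner product in~\eqref{e-one} has no sign. We will absorb it in the
terms $d_t^{(k)}$ of level $t$ and of the levels before it.
An entry can change by a large factor in one iteration, so we measure only
relative \emph{decreases}, and weight them at the iterate where the entry
is larger.

Fix a level and a coordinate. For $f=z$ or $f=w$, define
\[
S_{kl}(f)=z^{(k)}w^{(k)}\big(1-f^{(l)}/f^{(k)}\big)_+^2\quad(k\ge1),
\qquad S_{kl}(f)=0\quad(k\le0).
\]
Let $Z_t$ and $W_t$ be the sums of $S_{kl}(z)$ and $S_{kl}(w)$ over the
coordinates of level $t$ and over all ordered pairs $k,l\le K$ with
$1\le|k-l|\le2$. Let
\[
D_0=\sum_{k=2}^KH(z_0^{(k)}/z_0^{(k-1)}),\qquad
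D_t=\sum_{k=1}^K\ones^Td_t^{(k)}\quad(t\ge1).
\]
We show that, for an absolute constant $B\ge1$ and $1\le t\le q$,
\begin{gather}
W_t\le3Z_{t-1}+8Kn\delta,\label{e-W}\\
Z_0\le B(D_0+1),\qquad Z_t\le B(D_t/\theta_t+W_t),\label{e-Z}\\
\sum_{k=1}^K\inprod{\Delta w_t^{(k)}}{\Delta\psi_t^{(k)}+\Delta\chi_t^{(k-1)}}
\le62\,\omega_t\sqrt{W_tZ_t}.\label{e-cross}
\end{gather}

\begin{proof}[Proof of~\eqref{e-W}]
Let $k\ge1$. Each entry of $w_t^{(l)}/w_t^{(k)}$ is a convex combination
of the entries of $z_{t-1}^{(l)}/z_{t-1}^{(k)}$. Jensen's inequality for
the function $(1-\tau)_+^2$ gives
\[
w_t^{(k)}\circ\big(\ones-w_t^{(l)}/w_t^{(k)}\big)_+^2
\le A_t\Big(z_{t-1}^{(k)}\circ\big(\ones-z_{t-1}^{(l)}/z_{t-1}^{(k)}\big)_+^2\Big).
\]
Take the inner product with $z_t^{(k)}$. By \eqref{e-signs}
and~\eqref{e-accept}, the resulting weights satisfy
\[
z_{t-1}^{(k)}\circ A_t^Tz_t^{(k)}\le\frac{e^\delta}{1-21\omega_t}\,\rho_{t-1}^{(k)}
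\le3z_{t-1}^{(k)}\circ w_{t-1}^{(k)}+2\delta\ones.
\]
Summing over at most $4K$ pairs $(k,l)$ gives~\eqref{e-W}.
\end{proof}

\begin{proof}[Proof of~\eqref{e-Z}]
Let $t\ge1$ and fix a coordinate. We have $d^{(1)}=0$, and
by~\eqref{e-conc},
\[
d^{(k)}\ge\frac{\theta\,w^{(k-1)}(\Delta z^{(k)})^2}{4\max\{z^{(k)},z^{(k-1)}\}}.
\]
Hence $S_{k-1,k}(z)\le4d^{(k)}/\theta$. If $w^{(k)}\le2w^{(k-1)}$, then
also $S_{k,k-1}(z)\le8d^{(k)}/\theta$. Otherwise
$S_{k,k-1}(z)\le z^{(k)}w^{(k)}\le4S_{k,k-1}(w)$.
This bounds the terms with $|k-l|=1$.

Now let $|k-l|=2$, $k\ge1$, and $j=(k+l)/2$. If $z^{(j)}\ge z^{(k)}/2$ and
$w^{(j)}\ge w^{(k)}/2$, then the inequality
$(1-\tau\tau')_+\le(1-\tau)_++(1-\tau')_+$ gives
$S_{kl}(z)\le2S_{kj}(z)+8S_{jl}(z)$. Otherwise
$S_{kl}(z)\le z^{(k)}w^{(k)}\le4S_{kj}(z)+4S_{kj}(w)$.
Summing proves the bound on $Z_t$.

At level 0 the weights $z_0^{(k)}w_0^{(k)}$ equal one. Both $(1-\tau)_+^2$
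and $(1-1/\tau)_+^2$ are at most $2H(\tau)$, which bounds the terms with
$|k-l|=1$ and $l\ge1$. For $|k-l|=2$ and $l\ge1$ we have
$S_{kl}\le2S_{kj}+2S_{jl}$. The terms with $l\le0$ contribute at most~3.
\end{proof}

\begin{proof}[Proof of~\eqref{e-cross}]
Fix a coordinate and define
\[
X_k=(\Delta w^{(k)}\Delta z^{(k)})_-,\qquad
Y_{k,l,j}=(w^{(k)}-w^{(l)})_+(z^{(k)}-z^{(j)})_+=\sqrt{S_{kl}(w)S_{kj}(z)}.
\]
By~\eqref{e-slopes},
\begin{align*}
\Delta w^{(k)}\Delta\psi^{(k)}&\le26\omega\,(Y_{k,k-1,k-1}+Y_{k-1,k,k})-19\omega X_k,\\
\Delta w^{(k)}\Delta\chi^{(k-1)}&\le5\omega\,(\Delta w^{(k)}\Delta z^{(k-1)})_+.
\end{align*}
If $\Delta w^{(k)}$ and $\Delta z^{(k-1)}$ are both positive, we use
$\Delta z^{(k-1)}\le(z^{(k)}-z^{(k-2)})_++(\Delta z^{(k)})_-$.
If both are negative, we use
$-\Delta w^{(k)}\le(w^{(k-2)}-w^{(k)})_++(\Delta w^{(k-1)})_+$.
In all cases,
\[
(\Delta w^{(k)}\Delta z^{(k-1)})_+\le Y_{k,k-1,k-2}+Y_{k-2,k,k-1}+X_k+X_{k-1}.
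\]
Now sum over $k$ and the coordinates. We have $X_0=0$, and every other
$X_k$ has a coefficient at most $-9\omega$. By the Cauchy--Schwarz
inequality, each of the four families of terms $Y$ has sum at most
$\sqrt{W_tZ_t}$.
\end{proof}

\subsubsection{Ergodic convergence}

We show that the output~\eqref{e-out} satisfies
\begin{equation}\label{e-rate}
\eta(\hat z)=O(\Lambda/K+\epsilon/\Gamma).
\end{equation}
In particular, $\eta(\hat z)\le\epsilon$ for
$K=\lceil\Gamma\Lambda/\epsilon\rceil$.

\begin{proof}
We begin with the objective. In~\eqref{e-one0} write
$2-\tau=1-H(\tau)-\log\tau$ and sum over $k$. The logarithms telescope,
and \eqref{e-bounds} and~\eqref{e-Z} give
\begin{equation}\label{e-sum0}
\sum_{k=1}^KF_1^{(k)}\le K-Z_0/B+O(\Lambda+Kn\delta).
\end{equation}
For $t\ge1$, summing~\eqref{e-one} and using~\eqref{e-cross} gives
\begin{align*}
\sum_{k=1}^K(F_{t+1}^{(k)}-F_t^{(k)})
&\le7-D_t+62\,\omega_t\sqrt{W_tZ_t}+O(Kn\delta)\\
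&\le7-\frac{\theta_tZ_t}{2B}+O(\theta_t\Lambda^2)W_t+O(Kn\delta)\\
&\le7+\frac{\theta_{t-1}Z_{t-1}-\theta_tZ_t}{2B}+O(Kn\delta).
\end{align*}
The second step uses $D_t\ge\theta_tZ_t/B-\theta_tW_t$, the
arithmetic--geometric mean inequality, and
$\omega_t^2/\theta_t=4\theta_t\Lambda^2$. The third step uses~\eqref{e-W}
and $\theta_t\Lambda^2=\theta_{t-1}/\Gamma$, with $\Gamma$ large.
We add these inequalities for $t=1,\ldots,q$ to~\eqref{e-sum0}.
Since $\theta_0=1$, the terms $Z_t$ have a nonpositive sum. Therefore
\begin{equation}\label{e-obj}
\ones^T\bar z_q\le1+O(\Lambda/K+\epsilon/\Gamma).
\end{equation}

Next we consider the constraints. By \eqref{e-accept} and~\eqref{e-signs},
$p_t^{(k)}\ge(1-2\delta)w_t^{(k)}+g_t^{(k)}$. Equivalently,
\[
(1-2\delta)w_t^{(k)}+\Delta g_t^{(k)}\le A_{t+1}^Tu_{t+1}^{(k)}+\delta\ones.
\]
We average over $k$. We have $\sum_k\Delta g_t^{(k)}\ge0$ and,
by~\eqref{e-u}, $\sum_ku_{t+1}^{(k)}\le\sum_kz_{t+1}^{(k)}$. Using the
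convexity of $1/z_0$ for $t=0$, we obtain
\[
\frac{1-2\delta}{\bar z_0}\le A_1^T\bar z_1+\delta,\qquad
(1-2\delta)A_t\bar z_{t-1}\le A_{t+1}^T\bar z_{t+1}+\delta\ones
\quad(1\le t\le q),
\]
where $\bar z_{q+1}=1$. By~\eqref{e-stoch}, passing from $\bar z$ to
$\hat z$ increases the entries of $w_t$ by at most $\delta n(2n)^{t-1}$
for $t\ge1$. It increases the entries of $v_t$ by exactly
$\delta(2n)^{t+1}$ for $t<q$. Hence, at $\hat z$,
\[
z_0v_0\ge1-2\delta,\qquad\gamma_t\le\frac1{1-2\delta}\quad(t<q),\qquad
\gamma_q\le\frac{1+\epsilon/\Gamma}{1-2\delta}.
\]
Also $\ones^T\hat z_q\le\ones^T\bar z_q+\epsilon/\Gamma$. Substituting
these bounds and~\eqref{e-obj} in~\eqref{e-merit} gives~\eqref{e-rate}.
\end{proof}

\subsection{Computation of the update}\label{s-inner}

Fix an iteration $k$ and drop the superscript. In~\eqref{e-alg}, $p_q$ is a
known positive vector. For $t<q$,
\[
p_t=A_{t+1}^T\alpha_{t+1}(z_{t+1})+r_t
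\]
with a known positive vector $r_t$. For $\pi\ge\delta\ones$, let $E_t(\pi)$
denote the following system in the positive variables $z_t,\ldots,z_q$:
\[
z_t\circ p_t=\pi,\qquad
z_s\circ p_s=\kappa_s\,w_s\circ\alpha_s(z_s)+\delta\ones\quad(t<s\le q).
\]
We call a point \emph{$\xi$-accurate} if each of its entries is within a
factor $e^\xi$ of the corresponding entry of a solution.
By~\eqref{e-rho}, a $(\delta/4)$-accurate point for $E_0(2+\delta)$
satisfies~\eqref{e-accept}.

\subsubsection{Monotonicity}

If $z$ solves $E_t(\rho)$ and $z^\star$ solves $E_t(\rho^\star)$, then
\begin{equation}\label{e-stab}
d_{\rho^\star}(z_t,z_t^\star)+\frac\delta2\sum_{s>t}d_\ones(z_s,z_s^\star)
\le\KL(\rho^\star,\rho).
\end{equation}
In particular, the solution is unique and depends continuously on $\rho$.

\begin{proof}
Let $Q_s=\inprod{p_s-p_s^\star}{z_s-z_s^\star}$, so that $Q_q=0$.
For $s>t$ the equations read
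$p_s=\lambda_sw_s\circ\alpha_s'(z_s)+\delta/z_s$. By concavity,
\[
\alpha_s'(z_s)\circ(z_s-z_s^\star)\le\alpha_s(z_s)-\alpha_s(z_s^\star)
\le\alpha_s'(z_s^\star)\circ(z_s-z_s^\star).
\]
Together with $\tau+1/\tau-2\ge H(\tau)$, this gives
\[
Q_s\le\lambda_s\inprod{w_s-w_s^\star}{\alpha_s(z_s)-\alpha_s(z_s^\star)}
-\delta\,d_\ones(z_s,z_s^\star)
=\lambda_sQ_{s-1}-\delta\,d_\ones(z_s,z_s^\star).
\]
Since $\prod_s\lambda_s\le2$, we get
$Q_t\ge(\delta/2)\sum_{s>t}d_\ones(z_s,z_s^\star)$.
Now apply~\eqref{e-two}.
\end{proof}

\subsubsection{Linear convergence}

To solve $E_{t-1}(\pi)$ we use the analogue of~\eqref{e-nested}.
Given $\rho$, we obtain $z_t$ from $E_t(\rho)$ and set
\begin{equation}\label{e-em}
z_{t-1}=\pi\big/\big(A_t^T\alpha_t(z_t)+r_{t-1}\big),\qquad
\rho^+=\kappa_t(A_tz_{t-1})\circ\alpha_t(z_t)+\delta\ones.
\end{equation}
For any $z_t>0$ the result satisfies
\begin{equation}\label{e-mass}
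\rho^+\ge\delta\ones,\qquad\ones^T\rho^+\le\kappa_t\ones^T\pi+n\delta.
\end{equation}
The system $E_q(\pi)$ has the solution $\pi/p_q$. If $E_t$ is always
solvable, then $\rho\mapsto\rho^+$ is a continuous map of the compact convex
set~\eqref{e-mass} to itself. By Brouwer's theorem it has a fixed point,
and this gives a solution of $E_{t-1}(\pi)$. So all the systems are solvable.

Let $z^\star$ solve $E_{t-1}(\pi)$ and put
$\rho^\star=z_t^\star\circ p_t^\star$. We show that, for every $z_t>0$,
\begin{equation}\label{e-contr}
\KL(\rho^\star,\rho^+)\le(1-\theta_t)\,d_{\rho^\star}(z_t,z_t^\star).
\end{equation}

\begin{proof}
Define $\mu_{ji}=\kappa_t(A_t)_{ji}(z_{t-1})_i\,\alpha_t((z_t)_j)$ for
$j\ge1$ and $\mu_{0i}=\kappa_t(r_{t-1})_i(z_{t-1})_i$. Define $\mu^\star$
from $z^\star$ in the same way. Both arrays have column sums
$\kappa_t\pi_i$. For $j\ge1$ their row sums are $\rho_j^+-\delta$ and
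$\rho_j^\star-\delta$.

Put $\tau=z_t/z_t^\star$, $\tau_0=1$, and $\nu=z_{t-1}^\star/z_{t-1}$.
Then $\mu_{ji}=\mu_{ji}^\star\tau_j^{1-\theta}/\nu_i$, and therefore
$\kappa_t\pi_i\nu_i=\sum_{j\ge0}\mu_{ji}^\star\tau_j^{1-\theta}$.
The log-sum inequality and $\log\nu_i\le\nu_i-1$ give
\begin{align*}
\KL(\rho^\star,\rho^+)\le\KL(\mu^\star,\mu)
&=\sum_i\kappa_t\pi_i\log\nu_i-(1-\theta)\sum_{j\ge1}(\rho_j^\star-\delta)\log\tau_j\\
&\le\sum_{j\ge1}(\rho_j^\star-\delta)\big(\tau_j^{1-\theta}-1-(1-\theta)\log\tau_j\big).
\end{align*}
Finally, $\tau_j^{1-\theta}-1\le(1-\theta)(\tau_j-1)$.
\end{proof}

\subsubsection{Number of matrix--vector products}\label{s-count}

Set $\xi_0=\delta/4$ and $\xi_t=\theta_t\delta\xi_{t-1}^2/2000$.
Start from $\rho^{(1)}=\delta\ones$ and iterate~\eqref{e-em}, using a
$\xi_t$-accurate point for $E_t(\rho^{(i)})$ in step $i$. We show that
$\Lambda^{O(q)}$ steps give a $\xi_{t-1}$-accurate point for $E_{t-1}(\pi)$.

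\begin{proof}
By~\eqref{e-mass}, all vectors $\rho^{(i)}$ and $\rho^\star$ that occur in
the recursion for $E_0(2+\delta)$ have sum at most 3. Let
$V_i=\KL(\rho^\star,\rho^{(i)})$. Then $V_1\le3\Lambda$.
For $|x|\le\xi\le1$, the inequality $\tau\le2H(\tau)+2$ implies
\[
H(\tau e^x)\le H(\tau)+2\xi\tau+\xi\le(1+4\xi)H(\tau)+5\xi.
\]
We apply~\eqref{e-stab} to the exact solution of $E_t(\rho^{(i)})$, and
\eqref{e-contr} to the computed point. This gives
\[
V_{i+1}\le(1-\theta_t)\big((1+4\xi_t)V_i+15\xi_t\big)
\le(1-\theta_t/2)V_i+15\xi_t.
\]
Since $30\xi_t/\theta_t\le\delta\xi_{t-1}^2/48$, we have
$V_i\le\delta\xi_{t-1}^2/24$ after
$O(\theta_t^{-1}\log(\Lambda/(\delta\xi_{t-1})))$ steps. This number is
$\Lambda^{O(q)}$, because $\log(1/\xi_t)=O(2^qq\Lambda)$.

At such a step, \eqref{e-stab} shows that $H(\tau)\le\xi_{t-1}^2/12$ for
each ratio $\tau$ between an entry of the solution of $E_t(\rho^{(i)})$ and
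the same entry of $z^\star$. As $H(e^x)\ge x^2/3$ for $|x|\le1$, it follows
that $|\log\tau|\le\xi_{t-1}/2$. The computed vectors $z_t,\ldots,z_q$ are
thus within a factor $e^{\xi_{t-1}}$ of $z^\star$. By~\eqref{e-em}, so is
$z_{t-1}$.
\end{proof}

There are $q$ nested loops, so one update costs $\Lambda^{O(q^2)}$ products
and vector operations. By~\eqref{e-rate}, $O(\Lambda/\epsilon)$ updates
suffice. Since $\Lambda=O(m\log(n/\epsilon))$, this proves
Theorem~\ref{t-main}.

\section{Extensive-form games}\label{s-games}

We consider a two-person zero-sum game with perfect recall and $N\ge2$
leaves. The payoffs to the maximizer and the probabilities of chance moves
are positive. A \emph{pass} is a computation whose cost is linear in the
size of the game tree, after the padding described below.

\subsection{Sequence form}

\begin{theorem}\label{t-games}
Let $d\ge1$ and $0<\epsilon\le1/2$. Strategies for both players that
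guarantee the value of the game up to a factor $e^\epsilon$ can be computed
\begin{itemize}
\item in $O(\lceil(2d+2)\log N/\epsilon\rceil^{2d+2})$ passes, if the
minimizer moves at most $d$ times in every play;
\item in $(d\log(N/\epsilon))^{O(d^2)}/\epsilon$ passes, if each player
moves at most $d$ times in every play.
\end{itemize}
\end{theorem}

For payoffs in $[0,1]$, adding one to every payoff gives additive accuracy
$O(\epsilon)$.

\begin{proof}
We write the sequence-form linear program~\cite{vS} as a staircase program.
Insert moves with one action, at singleton information sets, in front of
the leaves, so that the minimizer moves exactly $d$ times in every play.
By perfect recall, each of the minimizer's information sets is preceded by
a unique sequence of that player's own actions.

For $s\le d$, index $x_s$ by the information sets of the $s$th move, and
the rows of $P_s$ and $C_s$ by the sequences of length $s$. The matrix
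$P_s$ has a one where the last action of the sequence is taken at the
information set. For $s<d$, $C_s$ has a one where the sequence leads to
the information set of move $s+1$. Index $x_{d+1}$ by the leaves.
The column of $C_d$ for a leaf has a single nonzero entry, in the row of
the minimizer's sequence for that leaf. It equals the payoff times the
product of the chance probabilities. Let $c=\ones$ and $P_{d+1}=I$.
All dimensions are at most $N$, and there are no zero rows or columns.

A behavior strategy of the maximizer assigns to each leaf the product of
the maximizer's action probabilities on the path to it. Let $\cK$ be the
set of these vectors. It is a polytope, by perfect recall~\cite{vS}.
The maximum in~\eqref{e-moreau} is attained by playing each action with
probability proportional to the total $\pi$-weight of the leaves that
follow it. This takes one pass.

For fixed $v\in\cK$, the largest feasible $x_{d+1},\ldots,x_1$ are given by
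backward induction, and $\ones^Tx_1$ is then the payoff against a best
response. So a primal feasible point gives a strategy that guarantees at
least its objective value. Given a positive dual feasible point, normalize
$y_s$ at each information set. The constraints in~\eqref{e-dual} show by
induction that the sequence probabilities of this strategy are at most
$y_s$. The strategy therefore concedes at most $\sigma_\cK(y_{d+1})$.
The first statement now follows from Theorem~\ref{t-nested} with $m=d+1$.

For the second statement, pad the maximizer's moves in the same way.
Replace~\eqref{e-last} by $d$ further stages, whose variables are weights
on the maximizer's sequences of length $d,\ldots,1$. Each entry of $x_{d+1}$
is bounded by the weight of its sequence. At each information set, the sum
of the weights of the actions is bounded by the weight of the preceding
sequence, and the empty sequence has weight one. Such weights are bounded
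by the sequence probabilities of their normalization, so these stages are
equivalent to~\eqref{e-last}. Weak duality for the added stages gives
$\sigma_\cK(y_{d+1})\le b^Ty_m$. Theorem~\ref{t-main} applies with $m=2d+1$.
\end{proof}

The idea of nesting a solver for the later moves inside an iteration for
the earlier ones is used, with regret minimization, in~\cite{BJB}.

\subsection{Refereed games}

In a refereed game~\cite{FK}, a polynomial-time referee with private coins
exchanges private messages with two competing players, in a fixed order.
One player wants the referee to accept the input, and the other wants it
to reject. The game decides a language if the acceptance probability under
optimal play is at least $2/3$ for members and at most $1/3$ for nonmembers.
In one round, the referee sends a message to each player and each replies.
Feige and Kilian proved that one-round games decide exactly PSPACE, and
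that games with polynomially many rounds decide every language in EXP.

\begin{theorem}\label{t-rg}
For every constant $d\ge1$, refereed games with $d$ rounds decide exactly
PSPACE. The upper bound holds even if only one of the players is limited
to $d$ messages.
\end{theorem}

\begin{proof}
By~\cite{FK}, only the upper bound needs proof. Let $\ell$ be the input
length, and let the limited player be the minimizer. The payoff is 2 if the
maximizer wins and 1 otherwise. Chance draws the referee's coins at the
root, and the information sets are the players' views.
Then $\log N$ is polynomial in $\ell$. The leaves, sequences and
information sets have names of polynomial length, and their incidences can
be computed in polynomial space by enumerating the plays.

The value is at least $5/3$ or at most $4/3$. To decide which, we run the
algorithm of Theorem~\ref{t-nested} with $\epsilon=1/10$ and compute the
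primal objective value. This computation is a circuit of depth
$L=\ell^{O(d)}$. A gate is named by loop counters and indices, and its
inputs can be found in polynomial space. The gates take sums, products,
quotients and maxima of two positive numbers, and $J$th roots.
There are no subtractions.

Each gate therefore at most doubles the largest error in the logarithms of
its inputs. It also at most doubles the largest absolute value of these
logarithms, up to an additive constant. Floating-point numbers with
$O(L)+\mathrm{poly}(\ell)$ bits thus give the result within one percent.
A depth-first evaluation stores one gate name and one such number per
level, so it uses polynomial space.
\end{proof}

\subsection{Dependence on the number of stages}

The same reduction limits what can be expected when $m$ grows.
Suppose the optimal value of~\eqref{e-prob} could be approximated within a
factor $1.1$ in space polynomial in $m$ and the logarithm of the input
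size. A uniform Boolean circuit of that depth would suffice.
Then $\mathrm{PSPACE}=\mathrm{EXP}$.

\begin{proof}
Take the refereed game of~\cite{FK} for a language in EXP. The second
construction in the proof of Theorem~\ref{t-games} gives an instance
of~\eqref{e-prob} with polynomially many stages. It has exponential size,
and its entries are computable in polynomial space. The assumed algorithm
distinguishes the values $4/3$ and $5/3$ in polynomial space.
\end{proof}

\section{Conclusions}

For staircase linear programs with a fixed number of stages, a Bregman
kernel that couples consecutive primal and dual blocks gives an $O(1/k)$
rate in relative accuracy, with only logarithmic dependence on the
dimensions and none on the data.
The parameters in Section~\ref{s-main} were chosen to keep the proofs
short. The resulting power of the logarithm is large, and we have not
tested the methods numerically.
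It is open whether the exponent $O(m^2)$ can be reduced to $O(m)$ while
keeping the factor $1/\epsilon$, and whether the nested loops can be
replaced by a single loop, possibly with a line search for the $\theta_t$.

\end{document}
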